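\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\g{\mathfrak{g}}
\def\calQ{\mathcal{Q}}
\def\mult{{\rm mult}}
\def\im{\Delta_+^{\rm im}}
\def\re{\Delta_+^{\rm re}}
\def\one{\mathbf{1}}
\def\e{\mathbf{e}}
\def\ii{\mathrm{i}}

\begin{document}

\title{Constant terms of Kac polynomials and the growth of root multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The constant term of a Kac polynomial is a root multiplicity of a Kac--Moody algebra. We prove an asymptotic formula for the root multiplicities of every symmetrizable Kac--Moody algebra of indefinite type, along every non-isotropic imaginary root. It is expressed through the first real zero of the Weyl--Kac denominator. A similar formula holds for the weight multiplicities of integrable modules. We thus obtain the asymptotic size of the middle cohomology of wild quiver varieties. We also show that Frenkel's bound fails for $E_{10}$ by an exponentially large factor.
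\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finite connected quiver without loops, with vertex set $I=\{1,\dots,r\}$, and let $v$ be a dimension vector. The Kac polynomial $A_v(q)$ counts the absolutely indecomposable representations of dimension $v$ over $\F_q$. Its coefficients are non-negative \cite{HLRV}. Letellier \cite{Let} describes it as the multiplicity of a generic linear character of ${\rm GL}_v(\F_q)$ in the permutation representation on ${\rm Rep}_{\F_q}(\Gamma,v)$. For indivisible $v$ he deduces the formula of Crawley-Boevey and Van den Bergh \cite{CBVdB}
\begin{equation}\label{cb}
A_v(q)=q^{-\frac12\dim\calQ_\xi}\sum_i\dim H_c^{2i}(\calQ_\xi,\C)\,q^i,
\end{equation}
where $\calQ_\xi$ is a generic quiver variety. By Hausel's proof \cite{Hau} of a conjecture of Kac, the constant term $A_v(0)$ is the multiplicity $\mult(v)$ of $v$ as a root of the Kac--Moody algebra of $\Gamma$.

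These results identify the numbers but do not say how large they are. The behaviour of the Betti numbers of large quiver varieties is the subject of \cite{HRV}. For the middle Betti number $\mult(v)$ the question is much older, and it makes sense for any Kac--Moody algebra. In finite and affine type the multiplicities are known. In indefinite type there are exact alternating sums and recursions, due to Berman--Moody \cite{BM}, Peterson (see \cite[Chapter 11]{Kac}) and Kang \cite{Kang}. There are generating series for roots of low level \cite{FF,KMW}, and upper bounds \cite{Bor,Nie,KLL,Tin}; see the survey \cite{CFL}. To our knowledge, no asymptotic formula for $\mult(nv)$ as $n\to\infty$ has been proved for any algebra of indefinite type. In this paper we prove one for all symmetrizable algebras.

Let $\g$ be the Kac--Moody algebra of an indecomposable symmetrizable generalized Cartan matrix of indefinite type and of size $r$. Let $V=\R^r$ have the simple roots $\alpha_1,\dots,\alpha_r$ as its basis, and let $(\,,)$ be the invariant form. Write $v\cdot y=\sum_iv_iy_i$ for $v\in V$ and $y\in V^*$, and write $\|\ \|$ for the Euclidean norm in these coordinates. Put
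$$
K=\{v\in V\mid v_i\geq0\text{ and }(v,\alpha_i)\leq0\text{ for all }i\}.
$$
Let $W$ be the Weyl group and $X^\circ\subset V^*$ the interior of the Tits cone. For a dominant integral weight $\Lambda$ put
\begin{equation}\label{E}
E_\Lambda(y)=\frac{\sum_{w\in W}\det(w)\,e^{-(\Lambda+\rho-w(\Lambda+\rho))\cdot y}}{\prod_{\gamma\in\re}(1-e^{-\gamma\cdot y})},\qquad E=E_0 .
\end{equation}
These functions are analytic on $X^\circ$, and their definition involves only $W$ and the real roots. Let $\Omega$ be the connected component of $\{y\in X^\circ\mid E(y)\neq0\}$ containing the points whose coordinates are all large. It is convex. Put
$$
h(v)=\inf_{y\in\Omega}v\cdot y .
$$
Our main result is the following.

\begin{theorem}\label{main}
(i) Every positive root $v$ with $(v,v)<0$ satisfies $\mult(v)\leq e^{h(v)}$.

\noindent (ii) Let $v\in K$ have positive coordinates. The infimum $h(v)$ is attained at a unique point $y(v)$ of $\partial\Omega$. Near this point $\partial\Omega$ is an analytic hypersurface, and its Gaussian curvature $\kappa(v)$ at $y(v)$ is positive. For each $\varepsilon>0$ we have
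\begin{equation}\label{asym}
\mult(v)=\frac{e^{h(v)}}{\sqrt{(2\pi)^{r-1}\,\kappa(v)\,\|v\|^{r+1}}}\,\Bigl(1+O\bigl(\|v\|^{-1}\bigr)\Bigr),
\end{equation}
uniformly for $v\in K\cap\Z^r$ with $\min_iv_i\geq\varepsilon\|v\|$.

\noindent (iii) Let $\Lambda$ be a dominant integral weight that is non-zero on some simple coroot. Then $E_\Lambda(y(v))>0$, and in the same range the integrable module $L(\Lambda)$ satisfies
$$
\dim L(\Lambda)_{\Lambda-v}=\frac{E_\Lambda(y(v))}{\|\nabla E(y(v))\|}\,\|v\|\,\mult(v)\,\Bigl(1+O\bigl(\|v\|^{-1}\bigr)\Bigr).
$$
\end{theorem}

Any positive root $v$ with $(v,v)<0$ is $W$-conjugate to an element of $K$. The support of that element is a connected subdiagram of indefinite type, with $s$ vertices say. Applying the theorem to this subdiagram gives
$$
\mult(nv)\sim c\,n^{-(s+1)/2}\lambda^n\qquad(n\to\infty)
$$
with explicit $c>0$ and $\lambda>1$. So every non-isotropic imaginary root is covered.

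If $\Gamma$ is neither Dynkin nor extended Dynkin, then (\ref{asym}) is an asymptotic formula for $A_v(0)$. By (\ref{cb}) it gives the middle Betti number of $\calQ_\xi$ when $v$ is indivisible. By \cite{Nak}, part (iii) gives the middle Betti numbers of the framed quiver varieties.

Let $p_n(k)$ be the number of partitions of $k$ into parts of $n$ colours. Frenkel \cite{Fr} conjectured that $\mult(v)\leq p_{r-2}(1-\frac12(v,v))$ for symmetric hyperbolic algebras. Kac, Moody and Wakimoto \cite{KMW} found counterexamples of level two in $E_{10}=E_8^{++}$. The next result shows that no constant or polynomial factor repairs the bound. For an over-extended Dynkin diagram $X_n^{++}$, the \emph{level} of a root is its coordinate at the last added vertex. We put $|v|=\sqrt{-(v,v)}$.

\begin{corollary}\label{frenkel}
(i) For $E_{10}$ there are a non-empty open cone in $K$ and $c>0$ such that all large lattice points $v$ of this cone satisfy
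$$
\mult(v)\geq e^{c\|v\|}\,p_8\bigl(1-\tfrac12(v,v)\bigr).
$$
(ii) Let $X_n\neq E_8$ be a simply laced Dynkin diagram. There is $\eta>0$ with the following property. If $v$ is a positive root of $X_n^{++}$ with $(v,v)<0$ and level less than $\eta|v|$, then all large multiples of $v$ satisfy Frenkel's bound.
\end{corollary}

By the denominator identity, $\mult(v)$ is essentially a coefficient of $-\log E$. We extract it by the smooth point method of Pemantle and Wilson \cite{PW}. The work is to show that this method always applies: the relevant zero of $E$ lies inside the Tits cone, is simple, is alone on its torus, and has non-zero curvature. Simplicity comes from comparing two facts. The positivity of the multiplicities forces the tangent cone of $\{E=0\}$ to be a union of hyperplanes, an argument close to those of Scott and Sokal \cite{SS} on completely monotone powers of polynomials. The differential equation behind Peterson's recursion then forces the normals of these hyperplanes to be orthogonal, and this leaves room for only one.

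We say nothing about the higher coefficients of $A_v(q)$, and we do not prove uniformity as $\varepsilon\to0$. We also do not decide Frenkel's conjecture for the algebra $A_1^{++}$ of \cite{FF}.

\section{The zeros of the denominator}

\subsection{Preliminaries}

Let $C=\{y\in V^*\mid y_i\geq0\text{ for all }i\}$, so that $X=WC$ is the Tits cone. For $y\in C$ put $J(y)=\{i\mid y_i=0\}$. Put $\one=(1,\dots,1)\in X^\circ$, so that $u\cdot\one$ is the height of $u$. We use the following facts from \cite{Kac}.

\begin{enumerate}
\item[(F1)] The cone $X$ is convex. It consists of the $y$ such that $u\cdot y<0$ for only finitely many positive roots $u$. A point $y\in C$ lies in $X^\circ$ if and only if $J(y)$ is of finite type (Proposition 3.12).

\item[(F2)] The set $\im$ of positive imaginary roots is the union of the $W$-orbits of the non-zero lattice points of $K$ with connected support (Theorem 5.4). Hence $(u,u')\leq0$ and $u\cdot y\geq0$ for $u,u'\in\im$ and $y\in X$.

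\item[(F3)] There is $v^0\in\Z_{>0}^r$ with $(v^0,\alpha_i)<0$ for all $i$. No non-zero vector with non-negative coordinates is orthogonal to all the $\alpha_i$ (Theorem 4.3).

\item[(F4)] Let $u\in\im$. If $(u,u)<0$, then $\bigoplus_{k\geq1}\g_{ku}$ is a free Lie algebra on homogeneous generators. If $(u,u)=0$, then $\bigoplus_{k\neq0}\g_{ku}$ and the element of the Cartan subalgebra dual to $u$ span an infinite Heisenberg algebra (Corollary 11.12).

\item[(F5)] Let $u\in\im$. Then $\mult(u+\alpha_i)\geq\mult(u)$ if $(u,\alpha_i)<0$, and $\mult(u-\alpha_i)\geq\mult(u)$ if $(u,\alpha_i)>0$ (Proposition 3.6).
\end{enumerate}

If $y\in X^\circ$, then $y-\epsilon\one\in X$ for some $\epsilon>0$. By (F1) and (F2),
\begin{equation}\label{height}
u\cdot y\geq\epsilon\,u\cdot\one\quad\text{for all $u\in\im$ and all but finitely many $u\in\re$.}
\end{equation}
In particular the sum of $e^{-u\cdot y}$ over the positive roots, taken without multiplicities, converges on $X^\circ$.

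Denote by $N_\Lambda$ and $\Pi$ the numerator and the denominator of (\ref{E}), and put $D=N_0$. The next lemma is essentially in \cite[Chapters 10 and 11]{Kac}.

\begin{lemma}\label{hol}
The functions $N_\Lambda$, $\Pi$ and $E_\Lambda$ are holomorphic on $X^\circ+\ii V^*$.
\end{lemma}

\begin{proof}
Let $y\in X^\circ$. The vector $\rho-w\rho$ is the sum of a set of positive real roots, and this set determines $w$. So the series $D(y)$ is dominated by $\prod_{\gamma\in\re}(1+e^{-\gamma\cdot y})$, which converges. The numbers $(\Lambda-w\Lambda)\cdot y$ are bounded below, since they are non-negative when $y\in C$. Thus $N_\Lambda$ and $\Pi$ converge absolutely on $X^\circ$. By convexity of the exponential they converge locally uniformly on $X^\circ+\ii V^*$.

The function $\Pi$ vanishes to order one along the distinct hyperplanes $\gamma\cdot y\in2\pi\ii\Z$, and nowhere else. On such a hyperplane the terms of $N_\Lambda$ indexed by $w$ and $s_\gamma w$ cancel.
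\end{proof}

\subsection{The domain of convergence}

In this section we define $\Omega$ as the interior of the set of $y\in V^*$ for which
\begin{equation}\label{series}
\sum_{u\in\im}\mult(u)\,e^{-u\cdot y}
\end{equation}
converges. Proposition \ref{domain} shows that this agrees with the definition in the introduction. The set $\Omega$ is convex and $W$-stable, and $\Omega+X\subset\Omega$. The multiplicities of the roots of height $k$ add up to at most $r^k$, so $\Omega$ contains every $y$ with all $y_i>\log r$.

\begin{proposition}\label{domain}
(i) If $u\in\im$, $(u,u)<0$ and $y\in\overline\Omega$, then $u\cdot y\geq\log\mult(u)$.

\noindent (ii) We have $\overline\Omega\subset X^\circ$.

\noindent (iii) The function $E$ is $W$-invariant. On $\Omega+\ii V^*$ we have $E=e^{-L}$, where
$$
L(y)=\sum_uc_u\,e^{-u\cdot y},\qquad c_u=\sum_{d\geq1,\ u/d\in\im}\frac{\mult(u/d)}d .
$$
(iv) The function $E$ vanishes on $\partial\Omega$.
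\end{proposition}

\begin{proof}
(i) All positive multiples of $u$ are roots. By (F4), $\g_u$ generates a free Lie algebra. Hence $\limsup_k\mult(ku)^{1/k}\geq\mult(u)$, and (i) follows from the convergence of (\ref{series}) on $\Omega$.

(ii) Let $y\in\overline\Omega$. Define a sequence in $Wy$, starting at $y$, by applying at each step the reflection $s_i$ for the most negative coordinate $y_i$. Stop if there is no negative coordinate. A step lowers $v^0\cdot y$ by at least $|y_i|$ and moves the point by $O(|y_i|)$. Since $v^0\cdot y\geq0$ on $\overline\Omega$, the sequence stops at, or converges to, a point $y^\infty\in C\cap\overline\Omega$. As $X^\circ$ is open and $W$-stable, it suffices by (F1) to show that $J(y^\infty)$ is of finite type.

Suppose $J(y^\infty)$ has a component of indefinite type. This component supports a root $u$ with $(u,u)<0$. By (F4) some multiple $u'$ of $u$ has multiplicity at least $2$. Indeed, if $\g_u$ and $\g_{2u}$ are both lines, they give two free generators. Then $u'\cdot y^\infty=0$ contradicts (i).

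Suppose $J(y^\infty)$ has an affine component, with null root $\delta$. The Heisenberg algebra of $\delta$ acts on $\bigoplus_{n\in\Z}\g_{v^0+n\delta}$, and its centre acts by the non-zero scalar $(v^0,\delta)$. The summands vanish for $n\ll0$, because the support of $\delta$ is not all of $I$. The lowest non-zero summand therefore generates a Fock module, and $\mult(v^0+n\delta)\to\infty$ as $n\to\infty$. But $(v^0+n\delta)\cdot y^\infty$ does not depend on $n$, and $v^0+n\delta$ has negative square for $n\geq0$. This contradicts (i) again.

(iii) By (ii) and (\ref{height}), the series $L$ converges on $\Omega+\ii V^*$. The denominator identity gives $E=e^{-L}$ when the coordinates of $y$ are large. By analytic continuation the equality holds on $\Omega+\ii V^*$. The invariance of $E$ follows from that of $L$.

(iv) This is Pringsheim's argument. Suppose $y^0\in\partial\Omega$ and $E(y^0)\neq0$. Then $L=-\log E$ extends holomorphically to a ball around $y^0$. Take $\epsilon>0$ small and $y\in\Omega$ with $|y_i-y_i^0|<\epsilon$ for all $i$. The Taylor series of $s\mapsto L(y-s\one)$ at $0$ converges at $s=2\epsilon$. All terms being non-negative, (\ref{series}) converges at $y-2\epsilon\one$. The coordinates of this point are smaller than those of $y^0$, so $y^0\in\Omega$, a contradiction.
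\end{proof}

Part (i) is Theorem \ref{main}(i). The next lemma says that the divergence of (\ref{series}) on $\partial\Omega$ is not concentrated on a thin set of roots.

\begin{lemma}\label{div}
Let $y^0\in\partial\Omega$ and $\varphi:\Z^r\to\R_{\geq0}$. Assume that there are $i\in I$ and $c>0$ with $\varphi(u)+\varphi(u+\alpha_i)\geq2c$ for all $u$. Then
$$
\sum_{u\in\im}\varphi(u)\,\mult(u)\,e^{-u\cdot y^0}=\infty .
$$
\end{lemma}

\begin{proof}
Since $E(y^0)=0$, we have $L(y^0+t\one)\to\infty$ as $t\to0^+$. By (\ref{height}), $L$ is bounded by a constant multiple of (\ref{series}) on this ray. So (\ref{series}) diverges at $y^0$. The roots of multiplicity one contribute a finite amount, again by (\ref{height}). Hence the sum over the roots of multiplicity at least $2$ diverges.

Let $u$ be such a root. By (F3) there is a vertex $k$ with $(u,\alpha_k)\neq0$. Choose it as close as possible to $i$ in the Dynkin diagram. By (F5) we may replace $u$ by $u+\alpha_k$ or $u-\alpha_k$ without lowering the multiplicity, and the new root is again in $\im$. If $k\neq i$, let $k'$ be a neighbour of $k$ closer to $i$. The old root was orthogonal to $\alpha_{k'}$, so the new one is not.

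Repeating this, we make a step $\pm\alpha_i$ after at most $r$ steps. One end $u'$ of that step satisfies
$$
\varphi(u')\geq c,\qquad\mult(u')\geq\mult(u),\qquad\|u'-u\|\leq r .
$$
The map $u\mapsto u'$ has fibres of bounded size and changes $u\cdot y^0$ by a bounded amount. The lemma follows.
\end{proof}

\subsection{Simplicity of the zero}

Fix $y^0\in\partial\Omega\cap C$ and put $J=J(y^0)$. The set $J$ is of finite type. Let $W_J$ be its Weyl group and $\Delta_J^+$ its set of positive roots. Let $P$ be the lowest homogeneous term of the Taylor series of $E$ at $y^0$, and let $m\geq1$ be its degree. Let $T=\R_{>0}(\Omega-y^0)$ be the open tangent cone of $\Omega$ at $y^0$. It is convex and contains $X^\circ$. In particular it contains $y^0$.

\begin{lemma}\label{split}
There are $b_1,\dots,b_m$ in the closed convex cone spanned by $\im$ such that $b_j\cdot y^0=1$ and
$$
P(y)=P(y^0)\prod_{j=1}^mb_j\cdot y,\qquad T=\{y\mid b_j\cdot y>0\text{ for all }j\}.
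$$
\end{lemma}

\begin{proof}
As $t\to0^+$, the functions $E^t(y)=t^{-m}E(y^0+ty)$ converge locally uniformly to $P$. On any compact subset of $T+\ii V^*$ they have no zeros for small $t$. By Hurwitz's theorem $P$ has no zeros on $T+\ii V^*$.

Let $\partial$ be the derivative in the direction $y^0$. The function $\partial E^t/E^t$ is the Laplace transform of the positive measure
$$
\sum_uc_u\,e^{-u\cdot y^0}\,(tu\cdot y^0)\,\delta_{tu}.
$$
By the continuity theorem for Laplace transforms, $\partial P/P$ is on $T$ the Laplace transform of a positive measure $\mu$. This measure is supported on the closed convex cone $Z$ spanned by $\im$. Since $\partial P/P$ is homogeneous of degree $-1$, we have $\mu(sB)=s\mu(B)$ for $s>0$. The slice $\{b\in Z\mid b\cdot y^0=1\}$ is compact by (\ref{height}). In polar coordinates we obtain a positive measure $\nu$ on this slice with
$$
\frac{\partial P}P(y)=\int\frac{d\nu(b)}{b\cdot y}\qquad(y\in T).
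$$
Take any $y\in V^*$ and write $P(y+sy^0)=P(y^0)\prod_{j=1}^m(s+\lambda_j)$ with $\lambda_j\in\C$. For large $s$ we have $y+sy^0\in T$, so
$$
\sum_j\frac1{s+\lambda_j}=\int\frac{d\nu(b)}{s+b\cdot y}.
$$
Thus the $\lambda_j$ are real, and the image of $\nu$ under $b\mapsto b\cdot y$ is $\sum_j\delta_{\lambda_j}$. Any finite set is separated by some $y$. Hence the support of $\nu$ has at most $m$ points, and these have integer masses. So $\nu=\sum_{j=1}^m\delta_{b_j}$, and setting $s=0$ gives the formula for $P$.

Since $P$ does not vanish on $T$, all the $b_j$ are positive on $T$. Conversely, let $b_j\cdot y>0$ for all $j$. Then $P$ does not vanish on the segment $\sigma$ from $y^0$ to $y$. For small $t$, the function $E$ therefore does not vanish on $y^0+t\sigma$. This segment starts in $\Omega$, so it stays in $\Omega$ by Proposition \ref{domain}(iv). Hence $y\in T$.
\end{proof}

\begin{lemma}\label{orth}
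The vectors $b_j$ lie in $K$, and $(b_j,b_k)=0$ for $j\neq k$.
\end{lemma}

\begin{proof}
Put $\Box=\sum_{i,k}(\alpha_i,\alpha_k)\,\partial_i\partial_k$, where $\partial_i=\partial/\partial y_i$. The vector $u=\rho-w\rho$ satisfies $(u,u)=2(\rho,u)=\sum_iu_i(\alpha_i,\alpha_i)$. Hence
$$
\Box D+\sum_i(\alpha_i,\alpha_i)\,\partial_iD=0 .
$$
So $\Box$ kills the lowest homogeneous term of $D=E\,\Pi$ at $y^0$. Up to a non-zero constant this term is $P\pi$, where $\pi(y)=\prod_{\gamma\in\Delta_J^+}\gamma\cdot y$. We have $\Box\pi=0$, because $\Box\pi$ is anti-invariant under $W_J$ and has smaller degree than $\pi$. Dividing $\Box(P\pi)=0$ by $P\pi$, we get
$$
\sum_{j\neq k}\frac{(b_j,b_k)}{(b_j\cdot y)(b_k\cdot y)}+2\sum_{\gamma\in\Delta_J^+}\sum_j\frac{(b_j,\gamma)}{(b_j\cdot y)(\gamma\cdot y)}=0 .
$$
The group $W_J$ fixes $y^0$ and $P$, so it permutes the $b_j$. Average the inner sum over the reflection $s_\gamma$. The identity becomes
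$$
\sum_{j\neq k}\frac{(b_j,b_k)}{(b_j\cdot y)(b_k\cdot y)}-\sum_{\gamma\in\Delta_J^+}\sum_j\frac{2\,(b_j,\gamma)^2}{(\gamma,\gamma)\,(b_j\cdot y)(s_\gamma b_j\cdot y)}=0 .
$$
Take $y\in T$. By (F2) we have $(b_j,b_k)\leq0$, so all the terms have the same sign and they all vanish. This gives $(b_j,b_k)=0$ for $j\neq k$, and $(b_j,\alpha_i)=0$ for $i\in J$.

Let $i\notin J$. The point $s_iy^0$ lies in $\overline\Omega$, so
$$
0\leq b_j\cdot(s_iy^0-y^0)=-\frac{2(b_j,\alpha_i)}{(\alpha_i,\alpha_i)}\,y_i^0 .
$$
As $y_i^0>0$, we get $(b_j,\alpha_i)\leq0$. The coordinates of $b_j$ are non-negative, so $b_j\in K$.
\end{proof}

\begin{proposition}\label{smooth}
Let $v\in K$ have positive coordinates. The function $v\cdot y$ attains its minimum on $\overline\Omega$ at a unique point $y^0$, and:

\noindent (i) $\nabla E(y^0)$ is a positive multiple of $v$;

\noindent (ii) $E(y^0+\ii\theta)\neq0$ for all $\theta\in\R^r\setminus2\pi\Z^r$;

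\noindent (iii) writing $y=(y_1,y')$, the set $\Omega$ is given near $y^0$ by $y_1>f(y')$, where $f$ is analytic and its Hessian $f''$ is positive definite.
\end{proposition}

\begin{proof}
Since $v\in K$, the coordinates of $wv-v$ are non-negative for all $w\in W$. So $v\cdot wy\geq v\cdot y$ for $y\in C$. We have $\overline\Omega=W(\overline\Omega\cap C)$, and $v\cdot y$ is proper on $C$. Hence the minimum is attained at a point $y^0\in\partial\Omega\cap C$. Uniqueness will follow from (iii) and the convexity of $\Omega$.

(i) The function $v\cdot y$ is non-negative on $T$. By Lemma \ref{split}, $v=\sum_jt_jb_j$ with $t_j\geq0$. Suppose that $m\geq2$, and let $S$ be the support of $b_1$.

If $S\neq I$, choose $i\notin S$ adjacent to $S$, so that $(b_1,\alpha_i)<0$. Since $v_i>0$, the vertex $i$ lies in the support of some $b_j$ with $j\geq2$. As $b_1\in K$, this gives $(b_1,b_j)<0$, contrary to Lemma \ref{orth}.

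If $S=I$, then $(b_1,b_2)=0$ and $b_2\in K$ force $(b_2,\alpha_i)=0$ for all $i$, contrary to (F3).

Thus $m=1$, and $\nabla E(y^0)$ is a non-zero multiple of $v$. The multiple is positive because $E>0$ on $\Omega$.

(ii) Put $\e=(1,0,\dots,0)$. We have $\e\in T\cap X$, so $y^0+t\e\in\Omega$ for all $t>0$. By Proposition \ref{domain}(iii),
$$
\log\frac{|E(y^0+t\e+\ii\theta)|}{E(y^0+t\e)}=\sum_uc_u\,e^{-u\cdot(y^0+t\e)}\,(1-\cos u\cdot\theta).
$$
Some $\theta_i$ is not in $2\pi\Z$, so Lemma \ref{div} applies to $\varphi(u)=1-\cos u\cdot\theta$. Hence the right side tends to infinity as $t\to0^+$. If $E(y^0+\ii\theta)=0$, the left side stays bounded above by (i). This is a contradiction.

(iii) By (i) we can write $E(y)=(y_1-f(y'))\,U(y)$ near $y^0$, with $f$ and $U$ analytic and $U>0$. By Proposition \ref{domain}, $\Omega$ is given there by $y_1>f(y')$. So $f$ is convex.

Suppose that the Hessian of $f$ at $(y^0)'$ vanishes on a vector $\theta'\neq0$. Put $\theta=(\nabla f\cdot\theta',\theta')$, with $\nabla f$ taken at $(y^0)'$. At every point $y^0+t\e$, the first and second derivatives of $y_1-f(y')$ in the direction $\theta$ vanish. Therefore
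$$
\sum_uc_u\,(u\cdot\theta)^2\,e^{-u\cdot(y^0+t\e)}=\partial_\theta^2L(y^0+t\e)=-\partial_\theta^2\log U(y^0+t\e)
$$
stays bounded as $t\to0^+$. This contradicts Lemma \ref{div} for $\varphi(u)=(u\cdot\theta)^2$.
\end{proof}

\section{Asymptotics of multiplicities}

\subsection{Extraction of coefficients}

Keep the notation of Proposition \ref{smooth}, and write $y(v)=y^0$. By part (iii) of that proposition the Gauss map of $\partial\Omega$ is a local diffeomorphism at $y^0$. So $y(v)$ depends continuously on the direction of $v$. At $(y^0)'$ the vector $(1,-\nabla f)$ equals $v/v_1$, and hence
\begin{equation}\label{curv}
\kappa(v)=\frac{\det f''}{(1+\|\nabla f\|^2)^{(r+1)/2}}=\Bigl(\frac{v_1}{\|v\|}\Bigr)^{r+1}\det f''>0 .
\end{equation}

Let $G$ be holomorphic on $X^\circ+\ii V^*$ and periodic under $2\pi\ii\Z^r$. On $\Omega+\ii V^*$ expand $G/E=\sum_ug_u\,e^{-u\cdot y}$. The following lemma is the smooth point estimate of \cite{PW} in our setting.

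\begin{lemma}\label{coef}
Uniformly for $v\in K\cap\Z^r$ with $\min_iv_i\geq\varepsilon\|v\|$, we have
$$
g_v=\frac{e^{h(v)}}{\sqrt{(2\pi v_1)^{r-1}\det f''}}\left(\frac{G(y(v))}{\partial_1E(y(v))}+O\bigl(\|v\|^{-1}\bigr)\right).
$$
\end{lemma}

\begin{proof}
The coefficient $g_v$ is the mean value of $e^{v\cdot y}G/E$ over the torus $y=y^0+\e+\ii\theta$, $\theta\in(\R/2\pi\Z)^r$. Fix $\theta'$, put $y'=(y^0)'+\ii\theta'$, and move the contour in $y_1$ to the left.

There are no poles with ${\rm Re}\,y_1>y_1^0$, since these points lie over $\Omega$. By Proposition \ref{smooth}(ii), on ${\rm Re}\,y_1=y_1^0$ the only possible pole is $y^0$ itself. By compactness there are a small ball $B$ around $0$ and $\delta,\delta'>0$ with the following properties.

For $\theta'\in B$, we can move the contour to ${\rm Re}\,y_1=y_1^0-\delta$. We cross only the simple pole $y_1=f(y')$, and this pole stays at distance at least $\delta/2$ from the new contour. For $\theta'\notin B$, we can move the contour to ${\rm Re}\,y_1=y_1^0-\delta'$ without meeting a pole.

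The shifted integrals are $O(e^{h(v)-\delta''v_1})$, where $\delta''=\min(\delta,\delta')$. The residues contribute
$$
\frac1{(2\pi)^{r-1}}\int_B\frac G{\partial_1E}\bigl(f(y'),y'\bigr)\,e^{v_1f(y')+v'\cdot y'}\,d\theta'.
$$
By Proposition \ref{smooth}(i) the exponent is stationary at $\theta'=0$. It equals
$$
h(v)-\tfrac12v_1\,f''(\theta',\theta')+O(v_1\|\theta'\|^3).
$$
As $f''$ is positive definite and $B$ is small, Laplace's method gives the stated formula.

The same $B$, $\delta$ and $\delta'$ can be used for all directions close to that of $v$. The directions allowed in the statement form a compact set, so the estimate is uniform.
\end{proof}

\subsection{Roots and weights}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is Proposition \ref{domain}(i). The geometric assertions of (ii) are Proposition \ref{smooth} and (\ref{curv}).

Apply Lemma \ref{coef} to $G=\partial_1E$. Then $G/E=-\partial_1L$, so $g_v=v_1c_v$. By (\ref{curv}), $c_v$ is given by the right side of (\ref{asym}). In particular $c_v=O(e^{h(v)})$. The vectors $v/d$ have the same direction as $v$, so
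$$
0\leq c_v-\mult(v)\leq\sum_{d\geq2,\ d\mid v}c_{v/d}=O\bigl(\|v\|\,e^{h(v)/2}\bigr).
$$
In our range $h(v)$ is at least a positive constant times $\|v\|$, by (\ref{height}). So this difference is negligible, and (\ref{asym}) follows.

For (iii), the Weyl--Kac character formula gives
$$
E_\Lambda/E=\sum_u\dim L(\Lambda)_{\Lambda-u}\,e^{-u\cdot y}
$$
on $\Omega+\ii V^*$. Let $i$ be a vertex with $(\Lambda,\alpha_i)>0$, and let $u$ be a positive root with $u_i\neq0$. Then $(\Lambda,u)>0$. Let $x_\Lambda$ be a highest weight vector. For $a\in\g_u$ and $b\in\g_{-u}$ we have
$$
ab\,x_\Lambda=(a,b)\,(\Lambda,u)\,x_\Lambda .
$$
The pairing between $\g_u$ and $\g_{-u}$ is perfect, so $b\mapsto b\,x_\Lambda$ is injective. Hence $\dim L(\Lambda)_{\Lambda-u}\geq\mult(u)$.

Apply Lemma \ref{div} to the indicator function of the condition $u_i\neq0$. It shows that $(E_\Lambda/E)(y^0+t\e)\to+\infty$ as $t\to0^+$. Since $E$ has a simple zero at $y^0$, we get $E_\Lambda(y^0)>0$. Now compare Lemma \ref{coef} for $G=E_\Lambda$ and for $G=\partial_1E$. The formula follows, because $v_1/\partial_1E=\|v\|/\|\nabla E\|$ at $y^0$.
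\end{proof}

\subsection{Example: the Kronecker quiver with three arrows}

Here $r=2$. With $x_i=e^{-y_i}$ we have
$$
D=1-x_1-x_2+x_1^4x_2+x_1x_2^4-x_1^{12}x_2^4-x_1^4x_2^{12}+\cdots .
$$
For $v=(n,n)$ the point $y(v)$ lies on the diagonal, by uniqueness. It corresponds to the smallest positive zero $x\approx0.55047$ of
$$
1-2x+2x^5-2x^{16}+2x^{45}-\cdots .
$$
Theorem \ref{main} gives $A_{(n,n)}(0)\sim c\,n^{-3/2}\lambda^n$ with $\lambda=x^{-2}\approx3.300$ and $c\approx0.487$. For $n=10$ this is about $2360$. The exact multiplicity is $2278$ (see the tables in \cite[Chapter 11]{Kac}).

\subsection{Frenkel's bound}

Let $\g$ be of type $X_n^{++}$, with $X_n$ simply laced. Let $Q$ be the root lattice of $X_n$ and $d$ its determinant. Write the vectors of the root lattice of $\g$ as $v=(\ell,k,\gamma)\in\Z\times\Z\times Q$, where $\ell$ is the level and $(v,v)=(\gamma,\gamma)-2\ell k$. Write $y=(\sigma,t,z)$, with
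$$
v\cdot y=\ell\sigma+kt+(\gamma,z),\qquad|y|^2=2\sigma t-(z,z).
$$
For $v$ and $y$ in the closed positive light cones we have $v\cdot y\geq|v|\,|y|$, with equality when $y$ is a positive multiple of $(k,\ell,-\gamma)$. Put $\beta=\pi\sqrt{n/3}$. Then $\log p_n(1-\frac12(v,v))\sim\beta|v|$ as $|v|\to\infty$. So we have to compare $\Omega$ with the hyperboloid $|y|=\beta$.

The level one part $\g_1$ is the basic module of the affine subalgebra, and its multiplicities are $p_n(1-\frac12(v,v))$ \cite{FF,KMW}. Its character is therefore
$$
\chi_1(y)=e^{-\sigma+t}\prod_{j\geq1}(1-e^{-jt})^{-n}\sum_{\gamma\in Q}e^{-t(\gamma,\gamma)/2-(\gamma,z)}.
$$
The transformation law of Dedekind's function and Poisson summation give
\begin{equation}\label{chi}
\chi_1(y)=d^{-1/2}\exp\Bigl(\frac{\beta^2-|y|^2}{2t}+\Bigl(1-\frac n{24}\Bigr)t\Bigr)\bigl(1+O(e^{-c/t})\bigr)
\end{equation}
as $t\to0^+$, for some $c>0$ and uniformly in $\sigma$ and $z$.

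\begin{proof}[Proof of Corollary \ref{frenkel}]
(ii) The part $\g_{>0}$ of positive level is generated by $\g_1$. So (\ref{series}) converges wherever $t>0$ and $\chi_1<1$. Let $y$ be the positive multiple of $(k,\ell,-\gamma)$ with $|y|=\beta$, so that $t=\beta\ell/|v|$. Here $d\geq2$. If $\ell/|v|$ is small, then $\chi_1(y)<1$ by (\ref{chi}), so $y\in\Omega$. As $\Omega$ is open, $h(v)<v\cdot y=\beta|v|$. We conclude by Theorem \ref{main}(i).

(i) Now $n=8$ and $d=1$. By the Serre presentation, $\g_{>0}$ is the quotient of the free Lie algebra on $\g_1$ by the ideal generated by one irreducible integrable module $R$ of level $2$ over affine $E_8$ (see \cite{KMW}). Let $\chi_2$ be the character of $R$. With $\mathcal U=U(\g_{>0})$ we have an exact sequence
$$
\mathcal U\otimes R\to\mathcal U\otimes\g_1\to\mathcal U\to\C\to0 .
$$
It gives the Golod--Shafarevich inequality: $1-\chi_1+\chi_2>0$ at every point where the character of $\mathcal U$ converges.

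Take $y=(\sigma,t,0)$ with $|y|=\beta$ and $t$ small, so that $\sigma=8\pi^2/(6t)$. By (F1) we have $y\in C\cap X^\circ$. By (\ref{height}) the roots of positive level are positive on a neighbourhood of $y$. So the character of $\mathcal U$ converges at every point of $\Omega$ near $y$.

Level two modules over affine $E_8$ have central charge $31/2$. By \cite[Theorem 13.14]{Kac},
$$
\chi_2(y)=O\bigl(e^{-2\sigma+(31/2)\pi^2/(6t)}\bigr)=O\bigl(e^{-\pi^2/(12t)}\bigr).
$$
By (\ref{chi}), $\chi_1(y)=e^{2t/3}(1+O(e^{-c/t}))$. Hence $1-\chi_1+\chi_2<0$ near $y$ when $t$ is small, and $y\notin\overline\Omega$.

There is therefore $v\in V$ with $h(v)>v\cdot y$. Since $\Omega+X\subset\Omega$, the vector $v$ is non-negative on $X$. As $E_{10}$ is hyperbolic, $\overline X$ is the closed positive light cone of $V^*$ \cite[Proposition 5.10]{Kac}. So $v$ lies in the closed positive light cone of $V$, and
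$$
h(v)>v\cdot y\geq\beta|v|.
$$
On this cone $h$ is non-negative, concave, homogeneous and $W$-invariant, and it is continuous on the interior. Adding a small interior vector to $v$ does not lower $h(v)$, so we may assume that $v$ is interior. We may then move $v$ into $K$ by $W$. By continuity there are $c>0$ and a non-empty open cone in $K$, contained in a range of Theorem \ref{main}(ii), on which $h(v)\geq\beta|v|+2c\|v\|$. The assertion follows from (\ref{asym}).
\end{proof}

\end{document}
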